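\documentclass[a4paper,12pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,geometry,hyperref}

\newtheorem{theo}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}
\newtheorem{defin}{Definition}
\newtheorem{rem}{Remark}
\newtheorem*{conj}{Conjecture}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\A}{\mathbb A}
\newcommand{\Cinf}{\mathcal C^\infty}
\newcommand{\inter}{\operatorname{int}}

\title{\textbf{Cascades of Homoclinic Classes\\ with Uniform Exponents}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Along any sequence of distinct homoclinic classes of a $\Cinf$ surface diffeomorphism the entropy tends to zero. We show that the Lyapunov exponents need not. This answers negatively, for smooth surface diffeomorphisms, a question of Crovisier and Pujals. Namely, among $\Cinf$ Kupka--Smale diffeomorphisms we construct:
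\begin{itemize}
\item[-] maps of the sphere with infinitely many horseshoes, each one a homoclinic class, and with the exponents of all periodic orbits bounded away from zero,
\item[-] maps of the sphere with zero entropy and infinitely many saddles whose exponents are bounded away from zero,
\item[-] maps with infinitely many such horseshoes arbitrarily close to the identity of any closed surface, and to any map in the absolute Newhouse domain.
\end{itemize}
\end{abstract}

\section{Introduction}

A first step in understanding a dynamical system is to split it into elementary pieces. A uniformly hyperbolic system has finitely many of them. The reason is that its saddles have stable and unstable manifolds of definite size, so that nearby saddles are homoclinically related\footnote{Two saddle orbits are homoclinically related if the unstable manifold of each one has a transversal intersection with the stable manifold of the other. The homoclinic class of a saddle is the closure of the union of the saddles related to it.}. Beyond uniform hyperbolicity there can be infinitely many homoclinic classes, and one would like to know whether only finitely many of them carry a definite amount of hyperbolicity.

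For surface diffeomorphisms this amount can be measured by the entropy or by the Lyapunov exponents. Given $\chi>0$, we say that a saddle or a hyperbolic set is \emph{$\chi$-hyperbolic} if each of its ergodic measures has one exponent larger than $\chi$ and one smaller than $-\chi$. The following is known.
\begin{enumerate}
\item Entropy bounded below (see \cite{BCS}): for every $h>0$, a $\Cinf$ diffeomorphism has finitely many homoclinic classes with entropy at least $h$.
\item Large exponents (see \cite{Gh}): a $\mathcal C^2$ diffeomorphism has finitely many homoclinic classes of measures whose exponents are large, the threshold depending on the map.
\item Finite smoothness (see \cite{BCSh, Bu} and the introduction of \cite{BCS}): for every finite $r$ there are $\mathcal C^r$ diffeomorphisms with infinitely many homoclinic classes containing $\chi$-hyperbolic saddles, for a fixed $\chi>0$.
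\end{enumerate}
By Ruelle's inequality, the entropy of an ergodic measure bounds the size of both exponents from below. Hence it is natural to ask whether the first result is a consequence of a stronger one about exponents. Crovisier and Pujals conjecture in \cite[\S3.3]{CP} that hyperbolicity has to degenerate along a sequence of unrelated saddles. They formulate the question for the H\'enon family and point out that it is not specific to that family.

\paragraph{Question.} Let $f$ be a $\Cinf$ diffeomorphism of a closed surface and let $\chi>0$. Is every collection of $\chi$-hyperbolic saddles, no two of which are homoclinically related, finite?

\bigskip

We prove that the answer is no. It remains no for Kupka--Smale diffeomorphisms, that is, when all periodic orbits are hyperbolic and their invariant manifolds meet transversally.

\paragraph{Theorem A.}
There exist $\chi>0$ and a $\Cinf$ Kupka--Smale diffeomorphism of the sphere whose non-wandering set is the disjoint union of two sources, horseshoes $\Lambda_1,\Lambda_2,\dots$ and a compact invariant set $K$, such that
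\begin{itemize}
\item[-] each $\Lambda_n$ is $\chi$-hyperbolic and is a homoclinic class,
\item[-] all exponents of all periodic orbits have modulus larger than $\chi$,
\item[-] the horseshoes accumulate only on $K$, and every ergodic measure on $K$ has a zero exponent.
\end{itemize}

In particular, a sequence of periodic measures with exponents bounded away from zero can converge to a measure with no hyperbolic ergodic component. Moreover, a Markov shift which codes all $\chi$-hyperbolic measures, as the one in \cite{Sa}, may need infinitely many irreducible components even for a $\Cinf$ map.

One might still expect that infinitely many $\chi$-hyperbolic saddles force at least one homoclinic intersection. For mildly dissipative H\'enon maps they force positive entropy, see \cite{CPT} and \cite[\S3.3]{CP}. This also fails in general.

\paragraph{Theorem B.}
There exist $\chi>0$ and a $\Cinf$ Kupka--Smale diffeomorphism of the sphere such that
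\begin{itemize}
\item[-] it has infinitely many saddles and all of them are $\chi$-hyperbolic,
\item[-] it has zero topological entropy and no homoclinic intersection.
\end{itemize}

The construction takes place in an annulus and it can start arbitrarily close to the identity. As a consequence, the phenomenon is dense in an open set of diffeomorphisms\footnote{The absolute Newhouse domain, see \cite{Tu}, is the open set of surface diffeomorphisms having a basic set with robust tangencies which contains both an area contracting and an area expanding periodic orbit.}.

\paragraph{Theorem C.}
Let $M$ be a closed surface. Consider the $\Cinf$ Kupka--Smale diffeomorphisms of $M$ which have, for some $\chi>0$, infinitely many homoclinic classes that are $\chi$-hyperbolic horseshoes. The $\Cinf$ closure of this set contains
\begin{itemize}
\item[-] every map with a periodic spot\footnote{See Definition \ref{spot}.}, in particular the identity,
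\item[-] the absolute Newhouse domain.
\end{itemize}

The known cascades of horseshoes are produced by homoclinic tangencies. In finite smoothness one inserts oscillations along an interval of tangency, see \cite{Bu}. This keeps the entropy bounded below, which by \cite{BCS} is impossible in class $\Cinf$. Infinite sequences of horseshoes also appear, in any regularity, next to certain quadratic tangencies of saddles with Jacobian one, see \cite{GS}. They take their hyperbolicity from a saddle whose invariant manifolds are tangent, and a Kupka--Smale map has no such saddle.

In our examples no saddle supplies the hyperbolicity. The horseshoes accumulate on a skew product over an irrational rotation. Their orbits first follow a repelling curve and then an attracting one. Both the expansion and the contraction act along the fibres, so one might expect them to cancel. However, a small shear between the two passages makes them act on different directions.

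The ingredients have the following origins. An induction in which each step creates a persistent object and restores the initial degeneracy goes back to Newhouse \cite{Ne}, and the use of successive rational rotations to Anosov and Katok \cite{AK}. Skew products in which an attracting and a repelling graph touch each other were constructed by Herman \cite{He}, Young \cite{Yo} and J\"ager \cite{Ja2}. The role of the negative Schwarzian derivative for such maps is studied in \cite{Ja1}. Orbits which follow a repelling curve are the canards of slow-fast systems, see \cite{GI}. The coding of the horseshoes by a contraction on sequences is as in the anti-integrable limit of \cite{AA}.

\bigskip

{\it Outline of the method.} We start with a skew product of the annulus over a rational rotation which has a smooth invariant graph. The graph is repelling in the fibres on average, but over one angle it attracts the whole fibre. We call this a bottleneck, see Definition \ref{bottle}.

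Changing the rotation by $1/T$ makes every orbit spend a time proportional to $T$ in the bottleneck. The fibres leave it with exponentially small length, see Lemma \ref{P}. Hence a perturbation which is $\Cinf$ small, although it varies on the scale $1/T$, decides which periodic points survive in each fibre.

This freedom is used twice. First, we create a new invariant graph with a new bottleneck, see Proposition \ref{newbottle}. Second, we detach from it an island of periodic points. A trapping region separates the two, so the island can be sheared without destroying the skew product near the new graph. Depending on its width, the island turns into a horseshoe or into a saddle and a sink, see Propositions \ref{hyp} and \ref{sink}. The lower bound for the exponents depends only on the average expansion along the graph, which is preserved during the induction.

\bigskip

Our maps are neither analytic nor area contracting, and the results say nothing about the H\'enon family itself. Moreover, each step of the construction needs an exact skew product. This suggests the following.

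\begin{conj}
For a $\Cinf$ generic diffeomorphism of a closed surface and every $\chi>0$, only finitely many homoclinic classes contain a $\chi$-hyperbolic saddle.
\end{conj}

\section{Preliminaries}

All maps are $\Cinf$. A \emph{trapping region} for $f$ is a compact set $N$ with $f(N)\subset\inter N$. A \emph{full orbit} is an orbit indexed by $\Z$. A \emph{horseshoe} is a locally maximal hyperbolic set made of finitely many disjoint compact pieces, cyclically permuted, whose return maps are conjugate to the full shift on two symbols. We use the following two classical theorems, see \cite{PM} and \cite[Chapter 18]{KH}.

\begin{theo}\label{KS}
The Kupka--Smale diffeomorphisms of a closed manifold are $\Cinf$ dense.
\end{theo}

\begin{theo}\label{persist}
Let $Y$ be compact and assume that the maximal invariant set $\Lambda$ of $f$ in $Y$ is hyperbolic and contained in $\inter Y$. If $g$ is $\mathcal C^1$ close to $f$, then the maximal invariant set of $g$ in $Y$ is hyperbolic and conjugate to $\Lambda$. The conjugacy and the hyperbolic splitting depend continuously on $g$.
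\end{theo}

The exponents of a measure on $\Lambda$ are integrals of continuous functions. Therefore, in Theorem \ref{persist}, being $\chi$-hyperbolic persists as well.

The class of increasing interval maps with negative Schwarzian derivative is closed under composition. It has the following well-known properties, see \cite[Chapters II and IV]{MS}.

\begin{lem}\label{schw}
If $g'>0$ and $g$ has negative Schwarzian derivative, then $(g')^{-1/2}$ is strictly convex and, for $y_1\ne y_2$,
\begin{equation}\label{cross}
g'(y_1)\,g'(y_2)<\left(\frac{g(y_1)-g(y_2)}{y_1-y_2}\right)^2 .
\end{equation}
\end{lem}

Fix $0<a\le 1/100$ and define, for $y\in[-1,1]$,
$$
S(y)=y+a\,(y-10y^3).
$$
The map $S$ is odd, $S'>0$ and $S'''<0$. In particular it has negative Schwarzian derivative. Set
$$
b=\log S'(0)>0,\qquad \gamma=\frac b{100},\qquad \chi=\frac b3 .
$$
Let $\T=\R/\Z$ and $\A=\T\times[-1,1]$. For $\alpha\in\T$ and $\psi:\T\to(-1,1)$ define the embedding $F_{\alpha,\psi}:\A\to\T\times\R$ by
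$$
F_{\alpha,\psi}(\theta,y)=\big(\theta+\alpha,\ S(y)-S(\psi(\theta))+\psi(\theta+\alpha)\big).
$$
It is the only map of the form $(\theta+\alpha,S(y)+v(\theta))$ which preserves the graph of $\psi$. The next definition lists the properties that are reproduced at each step of the induction.

\begin{defin}\label{bottle}
The map $F=F_{\alpha,\psi}$ has a \emph{bottleneck} if the following conditions hold:
\begin{itemize}
\item[$(F1)$] $F(\A)\subset\inter\A$ and $\alpha=p/q$ is rational, in lowest terms; we write $F^q(\theta,y)=(\theta,G_\theta(y))$,
\item[$(F2)$] $\int_\T|\log S'(\psi(\theta))-b|\,d\theta<\gamma$,
\item[$(F3)$] there exists $\theta_*$ such that $\psi(\theta_*)$ is the only fixed point of $G_{\theta_*}$, and its multiplier is smaller than $1$,
\item[$(F4)$] one of the two components of $\A\setminus\operatorname{graph}\psi$ contains no point $(\theta,y)$ with $G_\theta(y)=y$ and $G_\theta'(y)>1$.
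\end{itemize}
\end{defin}

\begin{rem}
Condition $(F2)$ is responsible for the size of the exponents. Condition $(F3)$ makes the perturbations small. Condition $(F4)$ is used only to control the dependence on $\theta$, see Lemma \ref{P}(iv).
\end{rem}

Fix a function $\psi_0:\T\to[0,\frac12]$ which takes the value $\frac12$ and vanishes outside an interval of length $10^{-3}$. It provides the starting point of the induction.

\begin{lem}\label{start}
The map $F_0=F_{0,\psi_0}$ has a bottleneck. It tends to the identity as $a\to0$.
\end{lem}
\begin{proof}
Let $k(y)=10y^3-y$. Then $G_\theta(y)=y-a\,(k(y)-k(\psi_0(\theta)))$, which gives the last claim. Condition $(F1)$ follows from $k(\pm1)=\pm9$ and $|k|\le\frac34$ on $[0,\frac12]$. On this interval $|\log S'-b|\le9a$, while $b\ge0.99a$. This gives $(F2)$. The equation $k(y)=k(\frac12)$ has only the solution $\frac12$, and $k'(\frac12)>0$. This gives $(F3)$. Finally, $k$ is strictly convex on $[0,1]$. Hence $k(y)=k(\psi_0(\theta))$ with $y>\psi_0(\theta)$ implies $k'(y)>0$, and $(F4)$ holds above the graph.
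\end{proof}

\section{Slow rotations}\label{slow}

In this section we change the rotation number slightly and estimate the long compositions of fibre maps. Throughout Sections \ref{slow}, \ref{second} and \ref{horse} we fix a map $F=F_{\alpha,\psi}$ with a bottleneck and an integer $r\ge2$. We may assume that $\theta_*=0$. Because $S$ is odd, after conjugating by $y\mapsto-y$ if necessary, we may also assume that $(F4)$ holds above the graph.

Let $T$ be a multiple of $q^2$ and let
$$
\alpha'=\alpha+\frac1T,\qquad \tilde F=F_{\alpha',\psi}.
$$
All statements in these three sections are for $T$ large enough. Constants may depend on $F$ and $r$, but not on $T$. Observe that $\tilde F\to F$ as $T\to\infty$. Every prime factor of $T$ divides $T/q$, so $\alpha'=(pT/q+1)/T$ is in lowest terms.

We use the fibre coordinate $u=y-\psi(\theta)$. In this coordinate $F$ and $\tilde F$ have the same fibre maps,
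$$
g_\theta(u)=S(\psi(\theta)+u)-S(\psi(\theta)).
$$
For $|x|\le 1/(2T)$ let $\theta_i=x+i\alpha'$. The fibres over these angles form the \emph{slice} $\A_i$, with coordinates $(x,u)$. The slices $\A_0,\dots,\A_{T-1}$ tile $\A$, $\A_T=\A_0$, and $\tilde F$ maps $\A_i$ into $\A_{i+1}$ preserving $x$. Let $b_i=\log g'_{\theta_i}(0)$. The angles $\theta_i$ are equally spaced, so $(F2)$ implies that, for all $x$,
\begin{equation}\label{riemann}
\sum_{i=0}^{T-1}|b_i-b|<\gamma T.
\end{equation}
Fix $\rho>0$ such that $|\psi|+4\rho<1$ and
\begin{equation}\label{rho}
|\log g_\theta'(u)-\log g_\theta'(0)|\le\gamma\quad\text{for all }\theta\text{ and }|u|\le4\rho .
\end{equation}

In the next lemma we choose a hyperbolic time, in the sense of Pliss, near the middle of the period.

\begin{lem}\label{pliss}
There exists an integer $j\in[0.45\,T,0.5\,T]$ such that $\sum_{l=i}^{j-1}(b_l-\gamma)\ge0$ for all $0\le i<j$ and all $x$.
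\end{lem}
\begin{proof}
Take $x=0$ and let $j\in[0,T/2]$ maximize $\sum_{l<j}(b_l-b/2)$. By (\ref{riemann}) this sum differs from $jb/2$ by less than $\gamma T$. Comparing with the time $\lfloor T/2\rfloor$ gives $j>\lfloor T/2\rfloor-0.04\,T$. By maximality, $\sum_{l=i}^{j-1}(b_l-b/2)\ge0$ for all $i<j$. Changing $x$ changes each $b_l$ by $O(1/T)$, which is less than $b/2-\gamma$.
\end{proof}

We split the period at time $j$ and define
$$
E_x=g_{\theta_{j-1}}\circ\dots\circ g_{\theta_0},\qquad
P_x=g_{\theta_{T-1}}\circ\dots\circ g_{\theta_j},\qquad
\lambda=e^{-0.4\,bT}.
$$
Both maps are increasing and fix $0$. The first one is strongly expanding near $0$.

\begin{lem}\label{E}
The inverse $L_x=E_x^{-1}$ is defined on $[-4\rho,4\rho]$. On this interval
$$
|L_x|,\ |\partial_uL_x|,\ |\partial_xL_x|\le\lambda .
$$
\end{lem}
\begin{proof}
For $0\le i\le j$ let $\rho_i=4\rho\exp\big(-\sum_{l=i}^{j-1}(b_l-\gamma)\big)$. By Lemma \ref{pliss}, $\rho_i\le4\rho$. By (\ref{rho}), $g'_{\theta_i}\ge\rho_{i+1}/\rho_i$ on $[-\rho_i,\rho_i]$. Hence every $u_j\in[-4\rho,4\rho]$ has successive preimages $u_i\in[-\rho_i,\rho_i]$, and $\partial u_0/\partial u_i\le\rho_0/\rho_i$. Because $|\partial_\theta g_\theta(u)|\le C|u|$ for a constant $C$,
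$$
|\partial_xL_x|\le\sum_{i<j}C\rho_i\,\frac{\rho_0}{\rho_{i+1}}=O(T\rho_0).
$$
Finally, (\ref{riemann}) gives $\rho_0/4\rho\le\exp(-0.45\,bT+1.5\,\gamma T)=e^{-0.435\,bT}$.
\end{proof}

The second map ends with the passage through the bottleneck.

\begin{lem}\label{P}
There exists a constant $c>0$ such that, with $\eta=e^{-cT}$, the following holds uniformly in $x$ and $u$:
\begin{itemize}
\item[(i)] $|P_x(u)|\le\eta$ on the whole fibre,
\item[(ii)] $|P_x(u)|\ge\rho e^{-\gamma T}$ if $|u|\ge\rho$,
\item[(iii)] $P_x'(u)\le\lambda$ if $u\ge\rho$,
\item[(iv)] $|\partial_xP_x(u)|\le e^{o(T)}P_x(u)$ if $u>0$.
\end{itemize}
\end{lem}
\begin{proof}
(i) By $(F3)$ the images of $[-1,1]$ under the iterates of $G_0$ shrink to a hyperbolic attracting fixed point. Hence there is a multiple $m$ of $q$ such that the fibre derivative of $F^m$ is smaller than $\frac12$ on the whole fibre over $0$. By continuity there is a constant $\delta\in(0,\frac14)$ such that the same holds for $\tilde F^m$ over $|\theta|\le2\delta$. Observe that $\theta_{T-im}=x-im/T$. Therefore $P_x$ ends with $\lfloor\delta T/m\rfloor$ blocks of length $m$, each of which halves lengths. The image of $P_x$ contains $0$, and (i) follows.

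(ii) By (\ref{rho}), and because $b_i-\gamma\ge-|b_i-b|$,
$$
\min\{|g_{\theta_i}(u)|,4\rho\}\ge e^{-|b_i-b|}\min\{|u|,4\rho\}.
$$
Iterate this inequality and use (\ref{riemann}).

(iii) By (\ref{cross}) and (i) we have $P_x'(u)P_x'(0)<(\eta/\rho)^2<1$. By (\ref{riemann}), $\log P_x'(0)\ge bT/2-\gamma T$.

(iv) Write $g_\theta(u)=u\,s(\theta,u)$, where $s$ is smooth and positive, and let $\ell=\log(g_\theta'(u)/s(\theta,u))$. The half annulus $\A^+=\{u\ge0\}$ is mapped into itself by $F$ and by $\tilde F$. Every orbit of $F$ converges to a periodic orbit, so all ergodic measures of $F$ are periodic. On $u=0$ we have $\ell=0$. Along a periodic orbit with $u>0$ the sum of $\log s$ vanishes. Thus the sum of $\ell$ is the logarithm of the multiplier, which is not positive by $(F4)$. Hence
$$
\lim_{n\to\infty}\frac1n\max_{\A^+}\sum_{i<n}\ell\circ F^i=\max_\mu\int\ell\,d\mu\le0,
$$
where $\mu$ ranges over the invariant probability measures of $F$ on $\A^+$. Given $\sigma>0$, choose $n$ such that all Birkhoff sums of $\ell$ of length $n$ on $\A^+$ are smaller than $\sigma n$. This remains true for $\tilde F$ when $T$ is large. As a consequence, the Birkhoff sums of $\ell$ under $\tilde F$ of length at most $T$ are bounded above by $o(T)$.

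Let $u_j=u>0$ and $u_{i+1}=g_{\theta_i}(u_i)$. Then $\partial_x\log u_j=0$ and
$$
\partial_x\log u_{i+1}=\partial_\theta\log s(\theta_i,u_i)+e^{\ell(\theta_i,u_i)}\,\partial_x\log u_i .
$$
The first term is bounded. It follows that $|\partial_x\log u_T|\le Te^{o(T)}=e^{o(T)}$.
\end{proof}

\section{Secondary bottlenecks}\label{second}

In this section we perturb $\tilde F$ to obtain a new map with a bottleneck. The return map of $\tilde F$ to $\A_0$ acts on the fibres by $Q_x=P_x\circ E_x$. In the next lemma we find the vertical translation for which its repelling fixed point collides with the attracting fixed point below it.

\begin{lem}\label{fold}
There exists a smooth function $z(x)\in(-\eta,0)$ such that $Q_x'<1$ to the left of $z(x)$, $Q_x'>1$ on $(z(x),0]$ and $Q_x''(z(x))>0$. Moreover
$$
\Delta_*(x):=z(x)-Q_x(z(x))\in(0,\eta).
$$
\end{lem}
\begin{proof}
By (\ref{riemann}), $Q_x'(0)>1$. Let $(z,0]$ be the maximal interval on which $Q_x'>1$. Then $|z|<|Q_x(z)|\le\eta$. Hence $z$ is an interior point of the fibre, $Q_x'(z)=1$ and $0<\Delta_*<\eta$. The convex function $(Q_x')^{-1/2}$ equals $1$ at $z$ and is smaller than $1$ at $0$. So its derivative at $z$ is negative, and it is larger than $1$ to the left of $z$. The implicit function theorem gives the smoothness of $z$.
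\end{proof}

Fix a constant $0<\kappa<1/100$ such that
\begin{equation}\label{kappa}
\int_\T|\log S'(\psi)-b|\,d\theta+15\,\kappa\max|\log S'-b|<\gamma .
\end{equation}
We will use three horizontal scales,
$$
\tau=\frac\kappa T,\qquad \epsilon=T^{-2r},\qquad \zeta=(2\eta)^{1/(2r)} .
$$
Observe that, by Lemma \ref{P},
\begin{equation}\label{scales}
2\lambda<\rho e^{-\gamma T}\le\eta,\qquad \zeta/\epsilon\to0,\qquad\epsilon/\tau\to0 .
\end{equation}

The perturbation is a vertical translation of $\A_0$ by an amount
$$
\Delta(x)=\Delta_-(x)+\Delta_0(x)+\Delta_+(x).
$$
The outer terms make $\Delta$ touch $\Delta_*$. Let $\beta_-$ and $\beta_+$ be fixed non-negative bump functions of $x/\tau$, with maximum $1$, supported in $(-5\tau,-4\tau)$ and $(9\tau,10\tau)$ respectively. Let $t_\pm\in(0,\eta)$ be the largest number with $t_\pm\beta_\pm\le\Delta_*$, and let $x_\pm$ be a point where equality holds. Define
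$$
\Delta_\pm(x)=t_\pm\,\beta_\pm(x)\big(1-(x-x_\pm)^2\big).
$$

The middle term creates the island. It comes in two versions, which lead to Theorem A and Theorem B. Fix functions $\omega,\beta:\R\to[0,1]$ such that $\omega=1$ on $[-2,7]$, $\omega$ is supported in $(-3,8)$, $\beta=0$ on $(-\infty,0]$ and $\beta=1$ on $[1,\infty)$. Define
\begin{align*}
\text{Case A:}\quad&\Delta_0(x)=-x^{2r}\,\omega(x/\tau),\\
\text{Case B:}\quad&\Delta_0(x)=-x^{2r}\,\omega(x/\tau)\left[\beta\big(-x/\lambda^{1/(2r)}\big)+\beta(x/\tau-4)\right].
\end{align*}
The function $\Delta$ is supported in $(-5\tau,10\tau)$ and it has the following properties:
\begin{itemize}
\item[$(\Delta1)$] $\Delta_*-\Delta$ is positive except at $x_\pm$, where it vanishes and has positive second derivative,
\item[$(\Delta2)$] $\Delta\ge0$ outside $[x_-,x_+]$, and $-x^{2r}\le\Delta\le0$ on $[-2\tau,7\tau]$,
\item[$(\Delta3)$] in Case A, $\Delta=-x^{2r}$ on $[-2\tau,7\tau]$,
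\item[$(\Delta4)$] in Case B, $\Delta=-x^{2r}$ on $[-2\tau,-\lambda^{1/(2r)}]\cup[5\tau,7\tau]$ and $\Delta=0$ on $[0,4\tau]$.
\end{itemize}
For $k\le r$, the $k$-th derivative of $\Delta_0$ is $O(\tau^{2r-k})$ and that of $\Delta_\pm$ is $O(\eta T^k)$. Hence
\begin{equation}\label{small}
\|\Delta\|_{\mathcal C^r}=O(T^{-r}).
\end{equation}
Let $F'$ be the map $\tilde F$ followed by the translation $(x,u)\mapsto(x,u+\Delta(x))$ in the slice $\A_0$. By (\ref{small}), $F'\to F$ in the $\mathcal C^r$ topology as $T\to\infty$.

\begin{prop}\label{newbottle}
There exists $\psi'$ such that $F'=F_{\alpha',\psi'}$ and this map has a bottleneck. In each slice, over $x\in[x_-,x_+]$, the graph of $\psi'$ passes through the lowest periodic point of the fibre.
\end{prop}
\begin{proof}
The return map of $F'$ to $\A_0$ acts on the fibres by $Q_x+\Delta(x)$. Its fixed points are the solutions of
$$
H_x(u):=u-Q_x(u)=\Delta(x).
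$$
At the bottom of the fibre $H_x\le-4\rho+\eta<\Delta(x)$. By Lemma \ref{fold}, $H_x$ increases from there up to $z(x)$, where it equals $\Delta_*(x)$, and then it decreases to $H_x(0)=0$. By $(\Delta1)$ there is a unique solution $u^-(x)\le z(x)$. Where $\Delta(x)\ge0$ there is also a unique solution $u^0(x)\in[z(x),0]$. Define $\phi=u^-$ on $[x_-,x_+]$ and $\phi=u^0$ elsewhere.

By the implicit function theorem $\phi$ is smooth away from $x_\pm$. Near $(x_\pm,z(x_\pm))$ the Morse lemma gives a smooth fibre coordinate $v$, increasing with $u$, in which $H_x=\Delta_*(x)-v^2$. By $(\Delta1)$ we can write $\Delta_*-\Delta=(x-x_\pm)^2k(x)^2$ with $k$ smooth and positive. The graph of $\phi$ is then $v=\pm(x-x_\pm)k(x)$. Hence $\phi$ is smooth everywhere.

Outside $[-5\tau,10\tau]$ we have $\phi=0$. Therefore the images of the graph of $\phi$ in the $T$ slices fit together into a smooth invariant graph $\psi'$, and $F'=F_{\alpha',\psi'}$. The map $F'$ identifies the periodic points of different slices, preserving their order and their multipliers. This proves the last claim, and it allows us to check the remaining conditions in $\A_0$.

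Condition $(F1)$ holds because $F'$ is close to $F$. The functions $\psi'$ and $\psi$ differ on a set of measure at most $15\kappa$, so $(F2)$ follows from (\ref{kappa}). At $x=-2\tau$ we have $\Delta<-2\eta$. There the return map sends the whole fibre to the left of $z(x)$, where its derivative is smaller than $1$. This gives $(F3)$. Finally, the only possible fixed point strictly below $\phi(x)$ is $u^-(x)$, whose multiplier is at most $1$. Hence $(F4)$ holds below the graph.
\end{proof}

\section{Horseshoes and saddles}\label{horse}

In this section we shear the island and describe the resulting dynamics. We work in the slice $\A_j$, where the return map of $F'$ acts on the fibres by
$$
R_x(u)=E_x\big(P_x(u)+\Delta(x)\big).
$$
By Lemma \ref{E}, $R_x(u)<-4\rho$ when $P_x(u)+\Delta(x)<-\lambda$, and $R_x(u)>4\rho$ when $P_x(u)+\Delta(x)>\lambda$. Together with Lemma \ref{P}, $(\Delta2)$ and (\ref{scales}), this gives for $x\in[-2\tau,7\tau]$
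\begin{align}
u\le-\rho\ \text{ or }\ \Delta(x)\le-2\eta\quad&\Longrightarrow\quad R_x(u)<-4\rho,\label{down}\\
u\ge\rho\ \text{ and }\ \Delta(x)=0\quad&\Longrightarrow\quad R_x(u)>4\rho.\label{up}
\end{align}
The shear will be supported in the \emph{notch}
$$
U=\{(x,u)\in\A_j\mid-2\tau<x<7\tau,\ u>-4\rho\}.
$$
Let $B=[\frac32\rho,\frac52\rho]$ and fix three functions, independent of $T$, as follows:
\begin{itemize}
\item[-] $w:\R\to[0,2]$ is non-decreasing, $w=0$ on $(-\infty,\rho]$, $w=2$ on $[4\rho,\infty)$ and $w(u)=1+u-2\rho$ on $B$,
\item[-] $\xi:\R\to[0,1]$ is non-increasing, $\xi=1$ on $(-\infty,1]$, $\xi=0$ on $[3,\infty)$, $\xi(2)=\frac12$ and $\xi'(2)<0$,
\item[-] $\Theta:\R^2\to[0,1]$ has bounded derivatives, equals $1$ on $[-1,6]\times[-\rho,\infty)$ and is supported in $[-\frac32,\frac{13}2]\times[-3\rho,\infty)$.
\end{itemize}
Over the slice $\A_j$ define
$$
h(x,u)=\Big(x+\epsilon\,\Theta(x/\tau,u)\big[\xi(x/\tau)\,w(u)-1\big],\ u\Big),
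$$
and let $h$ be the identity elsewhere. Then $\|h-\mathrm{id}\|_{\mathcal C^r}=O(T^{-r})$ and $h$ is a diffeomorphism of $\T\times\R$. Let
$$
\hat F=h\circ F'.
$$
This is an embedding of $\A$ into its interior, and $\hat F\to F$ in the $\mathcal C^r$ topology. In the next lemma we separate the new graph from the notch.

\begin{lem}\label{trap}
There exists a trapping region $Z\subset\A\setminus U$ for $\hat F$ which contains the graph of $\psi'$ and on which $\hat F=F'$. The orbit under $\hat F$ of every point of $\A_j\setminus U$ enters $Z$.
\end{lem}
\begin{proof}
Let $Y=\A\setminus U$. The map $F'^T$ preserves each fibre. By (\ref{down}), the points of $Y\cap\A_j$ with $x\in[-2\tau,7\tau]$ are mapped to $u<-4\rho$. Hence $F'^T(Y)\subset\inter Y$. Choose compact sets $Y_0=F'^T(Y),Y_1,\dots,Y_T=Y$ with $Y_i\subset\inter Y_{i+1}$ and define
$$
Z=\{\mathbf p\in\A\mid F'^i(\mathbf p)\in Y_{T-i}\text{ for }0\le i<T\}.
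$$
Then $Z\subset Y$ and $F'(Z)\subset\inter Z$. Because $h$ is the identity on $Y$, we have $\hat F=F'$ on $Z$.

A forward orbit of $F'$ which avoids $U$ is also an orbit of $\hat F$. From time $T$ on it lies in $Y_0$, and hence in $Z$. This applies to the points of $\A_j\setminus U$. It also applies to the graph of $\psi'$. Indeed, $R_x(-4\rho)<-4\rho$ for $x\in[-2\tau,7\tau]$, so the lowest fixed point of $R_x$ is below the notch.
\end{proof}

Consider now a full orbit of $\hat F$ in $\A$ which avoids $Z$. Denote by $(x_k,u_k)$, $k\in\Z$, its successive visits to $\A_j$. By Lemma \ref{trap} they all belong to $U$. By (\ref{down}), $u_k>-\rho$ and $\Delta(x_k)>-2\eta$ for all $k$. Using $(\Delta3)$ and $(\Delta4)$ we get
\begin{equation}\label{range}
|x_k|<\zeta\ \text{ in Case A},\qquad -\zeta<x_k<5\tau\ \text{ in Case B}.
\end{equation}
In particular $\Theta=1$ along the orbit, and
\begin{equation}\label{return}
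u_{k+1}=R_{x_k}(u_k),\qquad x_{k+1}=x_k+\epsilon\big[\xi(x_k/\tau)\,w(u_{k+1})-1\big].
\end{equation}

Let $J=[-\zeta,\zeta]$ in Case A and $J=[-\zeta,0]$ in Case B. The next lemma says that two consecutive heights determine the horizontal position, up to a choice of side, and that the dependence is exponentially weak.

\begin{lem}\label{wall}
For $u,u'\in B$, the equation $R_x(u)=u'$ has exactly one negative solution $x=X^-(u,u')$ in $J$. In Case A it also has exactly one positive solution $X^+(u,u')$ in $J$. The point $x=0$ is not a solution. The functions $X^\pm$ are smooth and
$$
|\partial_uX^\pm|,\ |\partial_{u'}X^\pm|\le e^{-0.38\,bT}.
$$
\end{lem}
\begin{proof}
The equation is equivalent to
$$
\Phi(x,u,u'):=P_x(u)+\Delta(x)-L_x(u')=0 .
$$
Write $P=P_x(u)$. We know that $2\lambda<P\le\eta$ and $|L_x|\le\lambda$. Hence $\Phi>0$ at $x=0$, and $\Phi<0$ at the endpoints of $J$ different from $0$, where $\Delta=-2\eta$.

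At a zero of $\Phi$ we have $|\Delta(x)|\ge P/2>\lambda$. By $(\Delta2)$--$(\Delta4)$ it follows that $\Delta=-x^{2r}$ near this point, and
$$
|\Delta'(x)|=\frac{2r\,|\Delta(x)|}{|x|}\ge\frac P\zeta .
$$
By Lemma \ref{E} and Lemma \ref{P}(iv), the other terms of $\partial_x\Phi$ are at most $e^{o(T)}P$. Because $1/\zeta$ is exponentially large, at every zero $\partial_x\Phi$ has the sign of $-x$ and
$$
|\partial_x\Phi|\ge P\ge\rho e^{-\gamma T}.
$$
Thus there is exactly one zero on each side. By Lemma \ref{E} and Lemma \ref{P}(iii) we have $|\partial_u\Phi|,|\partial_{u'}\Phi|\le\lambda$. The implicit function theorem bounds the derivatives of $X^\pm$ by $\lambda e^{\gamma T}/\rho\le e^{-0.38\,bT}$.
\end{proof}

Let $\Lambda$ be the union of the full orbits which avoid $Z$ and satisfy $x_k\in J$ for all $k$. The essential point of the next proposition is that $\chi$ depends neither on $F$ nor on $r$.

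\begin{prop}\label{hyp}
The set $\Lambda$ is compact and $\chi$-hyperbolic. In Case A the return map to $\Lambda\cap\A_j$ is conjugate to the full shift on two symbols. In Case B, $\Lambda$ is a saddle orbit of period $T$.
\end{prop}
\begin{proof}
Along an orbit of $\Lambda$ we have $\xi=1$, and (\ref{return}) gives $|w(u_k)-1|\le2\zeta/\epsilon$. By (\ref{scales}), $u_k\in\inter B$. Conversely, a full orbit whose visits lie in $J\times B$ avoids $Z$, because it keeps returning to $U$. Hence $\Lambda$ is compact, and its orbits are the solutions in $J\times B$ of
\begin{equation}\label{system}
x_k=X^{\sigma_k}(u_k,u_{k+1}),\qquad u_k=2\rho+\frac{x_k-x_{k-1}}\epsilon .
\end{equation}
Here $\sigma_k\in\{-,+\}$ is the sign of $x_k$. In Case B it is always $-$.

Let $\vartheta=e^{-0.38\,bT}/\epsilon$. Fix a sequence of signs and substitute the first equation into the second. We obtain a fixed point problem for $(u_k)\in B^\Z$. The corresponding operator maps $B^\Z$ into itself, because $\zeta/\epsilon\to0$. It has Lipschitz constant at most $4\vartheta<1$ for the supremum norm. Hence each admissible sequence of signs is realized by exactly one orbit. Since $x_k\neq0$, the sequence of signs depends continuously on the point of the compact set $\Lambda\cap\A_j$. This gives the conjugacy in Case A and the periodic orbit in Case B.

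Let $(\dot x_k,\dot u_k)$ be the orbit of a tangent vector. Differentiating (\ref{system}) we get
$$
|\dot u_k|\le\vartheta\big(|\dot u_{k-1}|+2|\dot u_k|+|\dot u_{k+1}|\big),
$$
and therefore
\begin{equation}\label{cone}
\max\{|\dot u_{k-1}|,|\dot u_{k+1}|\}\ge e^{0.37\,bT}\,|\dot u_k| .
\end{equation}
By the first equation in (\ref{system}), the pair $(\dot u_k,\dot u_{k+1})$ determines $\dot x_k$. So it is a system of linear coordinates on the tangent plane at $(x_k,u_k)$, depending continuously on the point. We use the maximum norm in these coordinates.

If $|\dot u_{k+1}|\ge|\dot u_k|$, then (\ref{cone}) gives $|\dot u_{k+2}|\ge e^{0.37\,bT}|\dot u_{k+1}|$. Thus this cone is mapped strictly into itself, and its vectors are expanded by $e^{0.37\,bT}$ at each return. In the same way, the cone $|\dot u_k|\ge|\dot u_{k+1}|$ is invariant and expanded by the same factor in the past. Hence $\Lambda$ is hyperbolic. The return time is $T$, so its exponents have modulus at least $0.37\,b>\chi$.
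\end{proof}

In Case A, by (\ref{range}), every full orbit which avoids $Z$ belongs to $\Lambda$. In Case B the remaining orbits are described by the next proposition.

\begin{prop}\label{sink}
In Case B, the map $\hat F$ has a hyperbolic sink of period $T$ outside $Z$. Every full orbit which avoids $Z$ and is different from $\Lambda$ converges to it.
\end{prop}
\begin{proof}
Let $W=\{(x,u)\in\A_j\mid0\le x\le4\tau,\ u\ge\rho\}$. By (\ref{up}) and $(\Delta4)$, on $W$ we have $R_x(u)>4\rho$, and the return map is
$$
(x,u)\mapsto\big(x+\epsilon\,[2\xi(x/\tau)-1],\ R_x(u)\big).
$$
The first coordinate is an increasing map of $[0,4\tau]$ into itself. All its orbits converge to the hyperbolic fixed point $2\tau$. In particular $W$ is mapped into itself. The map $R_{2\tau}$ fixes $0$ with multiplier larger than $1$. By (\ref{cross}) all its other fixed points have multiplier smaller than $1$, so exactly one of them lies in $u\ge\rho$. We obtain a hyperbolic sink which attracts $W$.

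Consider now a full orbit which avoids $Z$ and $W$, and assume that $x_k>0$ for some $k$. If $x_k\le4\tau$, then $u_k<\rho$ and $w(u_k)=0$. If $x_k>4\tau$, then $x_{k-1}>3\tau$ and $\xi(x_{k-1}/\tau)=0$. In both cases (\ref{return}) gives $x_{k-1}=x_k+\epsilon$. Repeating the argument we contradict (\ref{range}). Hence $x_k\in J$ for all $k$, and the orbit is $\Lambda$.
\end{proof}

\section{Cascades of homoclinic classes}

In this section we iterate the construction. Each step leaves behind the following persistent structure.

\begin{defin}
A pair of trapping regions $N'\subset N$ is a \emph{shell} if,
\begin{itemize}
\item[-] in Case A, the maximal invariant set in $N\setminus N'$ is a $\chi$-hyperbolic horseshoe,
\item[-] in Case B, $N\setminus N'$ contains a $\chi$-hyperbolic saddle orbit and a hyperbolic periodic sink, and all other full orbits in $N\setminus N'$ converge to the sink.
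\end{itemize}
\end{defin}

\begin{lem}\label{shell}
Being a shell is a $\mathcal C^1$ open condition on the map. The non-wandering points in $N\setminus N'$ are those of the horseshoe in Case A, and those of the saddle and the sink in Case B.
\end{lem}
\begin{proof}
A full orbit in $N\setminus\inter N'$ lies in $\inter N\setminus N'$. So in Case A we can apply Theorem \ref{persist} to $Y=N\setminus\inter N'$. In Case B we first add to $N'$ a small trapping neighborhood of the sink, and then we argue in the same way.

A point outside a trapping region whose orbit enters it is wandering. Hence the full orbit of a non-wandering point of $N\setminus N'$ stays in $N\setminus N'$. The second claim follows.
\end{proof}

The next proposition summarizes the three previous sections.

\begin{prop}\label{step}
Let $F=F_{p/q,\psi}$ have a bottleneck and let $N\subset\A$ be a trapping region for $F$ which contains the graph of $\psi$. Choose Case A or Case B. Then, arbitrarily $\Cinf$ close to $F$, there exist an embedding $\hat F:\A\to\inter\A$ and a map with a bottleneck $F'=F_{p/q+1/T,\psi'}$, with $T$ a large multiple of $q^2$, and there exists $N'\subset N$ such that
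\begin{itemize}
\item[-] the pair $N'\subset N$ is a shell for $\hat F$,
\item[-] $N'$ contains the graph of $\psi'$, and $\hat F=F'$ on $N'$.
\end{itemize}
\end{prop}
\begin{proof}
Every $\Cinf$ neighborhood of $F$ contains a $\mathcal C^r$ neighborhood, for some $r$. Apply the construction with this $r$ and with $T$ large. Then $N$ is a trapping region for $\hat F$. It contains the graph of $\psi$ in its interior, because this graph is invariant under $F$.

Each passage from $\A_j$ to $\A_0$ ends at a point with $|u|\le\eta+\max|\Delta|$, and this point belongs to $N$. A full orbit makes such passages at arbitrarily negative times. Hence all full orbits of $\hat F$ in $\A$ are contained in $N$. In particular this holds for the graph of $\psi'$, for $\Lambda$ and for the sink. Let $N'=N\cap Z$ and use Lemma \ref{trap}, (\ref{range}), Proposition \ref{hyp} and Proposition \ref{sink}.
\end{proof}

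Let now $M$ be a closed surface containing a copy of $\A$, and let $d\ge1$. For a diffeomorphism $f$ of $M$ we write $\bar f=f^d$. The reader interested only in Theorems A and B can take $d=1$.

\begin{prop}\label{induction}
Let $f_0$ be a diffeomorphism of $M$ such that $\A,f_0(\A),\dots,f_0^{d-1}(\A)$ are pairwise disjoint and $\bar f_0=F_0$ on $\A$. Choose Case A or Case B. Then every $\Cinf$ neighborhood of $f_0$ contains a Kupka--Smale diffeomorphism $f$ for which there exist compact sets $\A=N_0\supset N_1\supset\cdots$ such that
\begin{itemize}
\item[-] each pair $N_{n+1}\subset N_n$ is a shell for $\bar f$,
\item[-] on $N_\infty=\bigcap_nN_n$ the map $\bar f$ has no periodic points, it has zero topological entropy, and each of its ergodic measures has a zero exponent.
\end{itemize}
\end{prop}
\begin{proof}
Fix a complete metric for the $\Cinf$ topology. Let $\mathcal U_0$ be the given neighborhood, which we take open and so small that the disjointness holds for all its maps. We construct diffeomorphisms $f_n$, open sets $\mathcal U_n\ni f_n$, maps with a bottleneck $F_n=F_{\alpha_n,\psi_n}$, and trapping regions $N_n$ for $\bar f_n$, such that
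\begin{equation}\label{indhyp}
\operatorname{graph}\psi_n\subset N_n\qquad\text{and}\qquad\bar f_n=F_n\ \text{ on }N_n .
\end{equation}
For $n=0$ this is Lemma \ref{start}. Assume that stage $n$ has been constructed.

\medskip
{\it The new shell.} Apply Proposition \ref{step} to $F_n$ and $N_n$ to obtain $\hat F$, $N'$ and $F_{n+1}=F'$, with $F_{n+1}$ at distance less than $2^{-n}$ from $F_n$. The map $\hat F\circ F_n^{-1}$ is an embedding of the closed annulus $F_n(\A)\subset\inter\A$, and it is as close to the inclusion as we wish. It extends to a diffeomorphism $\varphi$ of $M$, close to the identity and supported in $\A$. Hence we may assume that $g=\varphi\circ f_n$ belongs to $\mathcal U_n$. Observe that $\bar g=\hat F$ on $N_n$. Define
$$
N_{n+1}=\bar g(N')\subset\inter N'.
$$
A full orbit avoids $N_{n+1}$ if and only if it avoids $N'$. Therefore $N_{n+1}\subset N_n$ is a shell for $\bar g$. Moreover $N_{n+1}$ contains the graph of $\psi_{n+1}$.

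\medskip
{\it Transversality.} Let $C'=\bigcup_{0\le i<d}g^i(N')$ and $C=\bigcup_{0\le i<d}g^i(N_{n+1})$, so that $C\subset\inter C'$. By Theorem \ref{KS} there is a Kupka--Smale diffeomorphism $\tilde g$ arbitrarily close to $g$. Interpolating with a fixed cutoff function we obtain a diffeomorphism $f_{n+1}$, arbitrarily close to $g$, which equals $g$ on $C$ and $\tilde g$ outside $C'$. It satisfies (\ref{indhyp}). If it is close enough to $g$, then it belongs to $\mathcal U_n$, the pair $N_{n+1}\subset N_n$ is still a shell, and every orbit which meets $C'$ enters $\inter N_{n+1}$.

Thus the periodic orbits of $f_{n+1}$ which avoid $N_{n+1}$ also avoid the compact set $C'$, and so do the orbits connecting two of them. Near all these orbits $f_{n+1}=\tilde g$. Hence these periodic orbits are hyperbolic and their invariant manifolds meet transversally.

Let $\mathcal P_{n+1}$ be the collection of those of period at most $n+1$. Their union is compact and they are hyperbolic, so $\mathcal P_{n+1}$ is finite. When a saddle appears for the first time in one of these collections, we fix compact local stable and unstable manifolds for it, depending continuously on the map. Choose $\mathcal U_{n+1}\ni f_{n+1}$ with diameter less than $2^{-n}$ and closure in $\mathcal U_n$ such that, for every $f\in\mathcal U_{n+1}$,
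\begin{itemize}
\item[(a)] $N_{n+1}\subset N_n$ is a shell for $\bar f$,
\item[(b)] the periodic orbits of period at most $n+1$ which avoid $N_{n+1}$ are the hyperbolic continuations of those in $\mathcal P_{n+1}$,
\item[(c)] for any two saddles $\mathcal O,\mathcal O'$ among them, $f^{n+1}(W^u_{\rm loc}(\mathcal O))$ is transversal to $f^{-n-1}(W^s_{\rm loc}(\mathcal O'))$.
\end{itemize}
This completes stage $n+1$.

\medskip
{\it The limit.} The sequence $f_n$ converges to a diffeomorphism $f$ which belongs to every $\mathcal U_n$. The sequence $F_n$ converges to a map $F_\infty(\theta,y)=(\theta+\alpha_\infty,S(y)+v(\theta))$. Let $T_n$ be the denominator of $\alpha_n$. Then $\alpha_{n+1}=\alpha_n+1/T_{n+1}$ and $T_{n+1}\ge T_n^2$, so that $0<\alpha_\infty-\alpha_n\le2/T_n^2$ for large $n$. Hence $\alpha_\infty$ is irrational.

The set $N_\infty$ is mapped into itself by $\bar f$ and it is contained in $\inter N_n$ for all $n$. By (\ref{indhyp}), $\bar f$ and $F_\infty$ agree on $N_\infty$ together with their derivatives. In particular $N_\infty$ contains no periodic point. The form $d\theta$ is invariant along $N_\infty$, so $0$ is an exponent of every ergodic measure there. The rotation has zero entropy, and so does each fibre because the fibre maps are monotone. The entropy of an extension is at most the entropy of the base plus the supremum of the entropies of the fibres, see \cite[Theorem 17]{Bo}. Hence the entropy on $N_\infty$ is zero.

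Finally, every periodic orbit of $f$ avoids $N_\infty$, and hence it avoids $N_n$ for all large $n$. By (b) it is hyperbolic. Every intersection between the invariant manifolds of two saddles is covered by (c) for $n$ large. Therefore $f$ is Kupka--Smale.
\end{proof}

To work on the sphere, we view it as $\T\times[-2,2]$ with each boundary circle collapsed to a pole. The map $F_0$ preserves each meridian and moves both boundary circles of $\A$ inward. Extend it to a diffeomorphism $f_0$ which preserves each meridian, moves all points outside $\A$ except the poles strictly toward $\A$, and doubles the distance to each pole near that pole. By Theorem \ref{persist}, for every $f$ close to $f_0$ the only non-wandering points outside $\A$ are two sources, with exponents close to $\log2>\chi$.

\paragraph{Theorem A.}
There exist $\chi>0$ and a $\Cinf$ Kupka--Smale diffeomorphism of the sphere whose non-wandering set is the disjoint union of two sources, horseshoes $\Lambda_1,\Lambda_2,\dots$ and a compact invariant set $K$, such that
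\begin{itemize}
\item[-] each $\Lambda_n$ is $\chi$-hyperbolic and is a homoclinic class,
\item[-] all exponents of all periodic orbits have modulus larger than $\chi$,
\item[-] the horseshoes accumulate only on $K$, and every ergodic measure on $K$ has a zero exponent.
\end{itemize}
\begin{proof}
Apply Proposition \ref{induction} to $f_0$, in Case A and with $d=1$. Let $\Lambda_n$ be the horseshoe in $N_{n-1}\setminus N_n$ and let $K$ be the set of non-wandering points in $N_\infty$. Lemma \ref{shell} gives the decomposition of the non-wandering set.

The homoclinic class of a saddle of $\Lambda_n$ contains $\Lambda_n$. It is a transitive set, so it is contained in every trapping region which it meets. Hence it lies in $N_{n-1}\setminus N_n$ and it equals $\Lambda_n$. The set $K$ contains no periodic point, which gives the second item. The third one follows from $\Lambda_n\subset N_{n-1}$ and Proposition \ref{induction}.
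\end{proof}

\begin{rem}
The entropy of $\Lambda_n$ is $(\log2)/T_n$. It tends to zero, in agreement with \cite{BCS}.
\end{rem}

\paragraph{Theorem B.}
There exist $\chi>0$ and a $\Cinf$ Kupka--Smale diffeomorphism of the sphere such that
\begin{itemize}
\item[-] it has infinitely many saddles and all of them are $\chi$-hyperbolic,
\item[-] it has zero topological entropy and no homoclinic intersection.
\end{itemize}
\begin{proof}
Apply Proposition \ref{induction} to $f_0$ in Case B. By Lemma \ref{shell}, the non-wandering set outside $N_\infty$ consists of the two sources and, in each shell, one sink and one $\chi$-hyperbolic saddle. There is no periodic point in $N_\infty$, and the first item follows.

Every ergodic measure is either periodic or carried by $N_\infty$. By the variational principle the entropy is zero. A homoclinic intersection would be transversal, and it would create positive entropy.
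\end{proof}

\section{Periodic spots}

In this section we place the construction inside a disc on which an iterate of the map is the identity.

\begin{defin}\label{spot}
A \emph{periodic spot} of period $d$ for $f$ is a closed disc $D$ such that $D,f(D),\dots,f^{d-1}(D)$ are pairwise disjoint and $f^d$ is the identity on $D$.
\end{defin}

The following result is due to Turaev, see \cite[Section 2]{Tu}.

\begin{theo}\label{turaev}
For every $r\ge2$, the diffeomorphisms with a periodic spot are $\mathcal C^r$ dense in the absolute Newhouse domain.
\end{theo}

\paragraph{Theorem C.}
Let $M$ be a closed surface. Consider the $\Cinf$ Kupka--Smale diffeomorphisms of $M$ which have, for some $\chi>0$, infinitely many homoclinic classes that are $\chi$-hyperbolic horseshoes. The $\Cinf$ closure of this set contains
\begin{itemize}
\item[-] every map with a periodic spot, in particular the identity,
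\item[-] the absolute Newhouse domain.
\end{itemize}
\begin{proof}
Let $D$ be a periodic spot of period $d$ for $f_*$, and embed $\A$ in $\inter D$. By Lemma \ref{start}, for $a$ small the map $F_0$ extends to a diffeomorphism $\varphi_a$ supported in $D$, with $\varphi_a\to\mathrm{id}$ as $a\to0$. The map $f_0=\varphi_a\circ f_*$ is close to $f_*$ and it satisfies the hypotheses of Proposition \ref{induction}.

In Case A we obtain a Kupka--Smale map $f$ close to $f_0$, with a horseshoe of $f^d$ in each shell. The orbits of these sets under $f$ are disjoint $(b/3d)$-hyperbolic horseshoes. The same argument as for Theorem A, with the trapping regions $N_n$ of $f^d$, shows that each of them is a homoclinic class. This proves the first item.

A $\mathcal C^r$ map with a periodic spot can be $\mathcal C^r$ approximated by $\Cinf$ maps with a periodic spot. Indeed, the $d$-th iterate of a smooth approximation is $\mathcal C^r$ close to the identity on $D$, and a small smooth correction makes it the identity on a smaller disc. The second item now follows from the first one and Theorem \ref{turaev}.
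\end{proof}

\end{document}
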